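\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\dist}{dist}

\title{Hypercubes at the Dirac threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Blow-up Lemma and its extensions apply to graphs of bounded average degree. We consider instead the hypercube $Q_n$, whose degree is logarithmic in its order. We prove that for each $\eps>0$ there is $C$ such that a bipartite graph with classes of sizes $C2^n$ and $2^n$ contains $Q_n$ whenever all vertices of the larger class have degree at least $(\frac12+\eps)2^n$. Consequently every $N$-vertex graph of density $\frac12+\eps$ contains a hypercube of order linear in $N$. If its minimum degree is at least $(\frac12+\eps)N$, then boundedly many disjoint hypercubes of equal size cover all but an arbitrarily small fraction of its vertices.

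In contrast, we show that for some absolute constant $c>0$ minimum degree $(\frac12+c)2^n$ does not force a spanning copy of $Q_n$. Thus the Bandwidth Theorem fails for hypercubes.
\end{abstract}

\section{Introduction}

Thanks to the Blow-up Lemma of Koml\'os, S\'ark\"ozy, and Szemer\'edi~\cite{KSS}, much is known about the minimum degree needed to force large sparse subgraphs. For bipartite subgraphs the answer is usually the one in Dirac's theorem. A large $N$-vertex graph with minimum degree $(\frac12+\eps)N$ can be tiled with copies of any fixed bipartite graph~\cite{AY}, and by the Bandwidth Theorem~\cite{BST} it contains every bipartite $N$-vertex graph of bounded degree and bandwidth $o(N)$. B\"ottcher, Kohayakawa, Taraz, and W\"urfl~\cite{BKTW} extended the Blow-up Lemma to graphs of growing degree and bounded arrangeability, and deduced a tiling theorem for tiles of linear size. Lee~\cite{Lee} treated almost spanning graphs of bounded degeneracy and small bandwidth.

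However, the constants in these results deteriorate as the average degree grows. Random host graphs show that one cannot go beyond logarithmic average degree, and the basic test case at this limit is the hypercube $Q_n$. This is the graph on $\{0,1\}^n$ in which two vectors are adjacent if they differ in one coordinate. It is bipartite and has bandwidth $O(2^n/\sqrt n)$~\cite{Harper}. The random graph $\mathcal G(2^n,p)$ contains it for $p>\frac12$, as shown by Alon and F\"uredi~\cite{AF}, and even for $p>\frac14$, as shown by Riordan~\cite{Rio}.

Much less is known for arbitrary dense hosts. At density $\frac12$, dependent random choice finds $Q_n$ in graphs of order $4^{n+o(n)}$~\cite{FS}, and Tikhomirov~\cite{Tik} reduced this to $2^{(2-c)n}$ for a small $c>0$. A recent preprint of OpenAI~\cite{OAI} proves that the Ramsey number of $Q_n$ is $O(2^n)$. That proof uses the absence of a cube in both colours and does not give a density theorem.

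In this paper we show that, at Dirac's threshold, near-perfect tilings by hypercubes of linear size always exist, whereas a spanning hypercube need not.

\paragraph{The embedding theorem.}
The following result takes the place of the Blow-up Lemma.

\begin{thm}[Cube embedding theorem]\label{thm:main}
For every $\eps>0$ there is $C$ such that the following holds for all $n\ge1$. Let $G$ be a bipartite graph with classes $X$ and $Y$, where $|X|\ge C2^n$ and $|Y|=2^n$. If every vertex of $X$ has at least $(\frac12+\eps)|Y|$ neighbours, then $G$ contains $Q_n$.
\end{thm}

The constant $\frac12$ is best possible, since all vertices of $X$ may have the same neighbourhood.

\paragraph{Applications.}
Our first application is a counterpart for hypercubes of the tiling theorem in~\cite{BKTW}.

\begin{thm}\label{thm:tiling}
For every $\eps>0$ there is $C$ such that the following holds whenever $2^n\ge(\log N)^2$. Every $N$-vertex graph with minimum degree at least $(\frac12+\eps)N$ contains vertex disjoint copies of $Q_n$ covering all but at most $C2^n$ vertices.
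\end{thm}

So the number of copies is within an additive constant of $N/2^n$, even when $2^n$ is linear in $N$. Unbalanced complete bipartite graphs show that $\frac12$ cannot be lowered. Our second application is a linear density theorem.

\begin{thm}\label{thm:density}
For every $\eps>0$ there is $C$ such that every graph with $N\ge C2^n$ vertices and at least $(\frac12+\eps)\binom N2$ edges contains $Q_n$.
\end{thm}

We do need $\eps>0$ here, so we do not recover the Ramsey bound of~\cite{OAI}.

\paragraph{Spanning cubes.}
Erd\H os~\cite{Erd} asked whether minimum degree $\theta 2^n$, for some constant $\theta<1$, forces $Q_n$ in a graph on $2^n$ vertices. The Bandwidth Theorem, the results on random graphs and Theorem~\ref{thm:tiling} all suggest that every $\theta>\frac12$ should work. This is false, and it remains false if the host has almost twice as many vertices as the cube.

\begin{thm}\label{thm:lower}
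For every $1\le b<2$ there is $c>0$ such that for all large $n$ and all $2^n\le N\le b2^n$ there is an $N$-vertex graph with minimum degree at least $(\frac12+c)N$ and no copy of $Q_n$.
\end{thm}

Our constant $c$ is very small, and we do not determine the threshold for spanning cubes.

\paragraph{Methods.}
We embed the odd vertices of $Q_n$ into $Y$ and then match the even vertices into $X$. Here we follow a strategy from~\cite{OAI}. Each even vertex selects a nearby random \emph{centre}, which carries a hidden random tuple from $X$, and incompatible centres are discarded. Each odd vertex is mapped to a common neighbour of the few tuples selected around it. The conditional law of a hidden tuple, given the images of the $n$ neighbours of an even vertex, then provides a fractional matching. The moment argument in Lemma~\ref{lem:loads} also appears in~\cite{OAI}. We use no result of that paper.

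There are two main difficulties. Firstly, we have no second colour, and hence no control over small subsets of $G$. Nearby tuples must have many common neighbours, yet distant ones must be so different that no part of $G$ is overused. We achieve this with a sequence of \emph{frames}, which alternate between $X$ and $Y$. Each frame arises from the previous one by Bayes' rule, which almost preserves the expected use of every host vertex. Secondly, a bounded number of frames can only handle polylogarithmically many constraints at a time. We therefore give a selection procedure in which each odd vertex sees only polylogarithmically many centres. It uses geometrically distributed radii, as in~\cite{LS}.

Theorem~\ref{thm:lower} rests on an isoperimetric fact: if one side of a balanced cut of $Q_n$ has an independent boundary, then the cut edges contain a subgraph of minimum degree $\Omega(n)$.

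\paragraph{Structure.}
Section~\ref{sec:prelim} collects notation and tools. We construct the frames in Section~\ref{sec:frames} and the centres in Section~\ref{sec:centres}, and prove Theorem~\ref{thm:main} in Section~\ref{sec:proof}. Section~\ref{sec:opt}, which can be read on its own, contains the proof of Theorem~\ref{thm:lower}. The two applications are derived in Section~\ref{sec:appl}.

\section{Notation and preliminaries}\label{sec:prelim}

Logarithms are natural, $\avg$ denotes the arithmetic mean, and $x^+$ and $x^-$ are the positive and negative parts of $x$. A vertex of $Q_n$ is even or odd according to its coordinate sum.

\subsection{Measures}

Inequalities between measures are pointwise. For a measure $\mu$ on a finite set $Z$ put $\hat\mu(z)=|Z|\mu(z)$, and write $\mu\preceq M$ if $\hat\mu\le M$. For a probability measure put $D(\mu)=\sum_z\mu(z)\log\hat\mu(z)$. The function $D$ is convex, and
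\begin{equation}\label{eq:plus}
\sum\nolimits_z\mu(z)(\log\hat\mu(z))^+\le D(\mu)+1.
\end{equation}
If $\mu\preceq M$ is a probability measure on $Z^I$, then its marginals satisfy $\sum_{a\in I}D(\mu_a)\le\log M$, by subadditivity of entropy. We use the Birkhoff--von Neumann theorem in the following form.

\begin{fact}\label{fact:BvN}
If probability measures $\mu_v$ $(v\in V)$ on $Z$ satisfy $\sum_v\mu_v\le1$, then there is a random injection $f\colon V\to Z$ such that each $f(v)$ has law $\mu_v$.
\end{fact}

\subsection{A local lemma with loads}

Given finitely many independent random variables, a \emph{scope} of an event or a function is a set of these variables which determines it.

\begin{lem}\label{lem:loads}
Fix $0<\eta<\frac1{10}$ and let $n\to\infty$. Consider finitely many bad events of probability at most $q$, each with a scope. For each $v$ in a finite set $V$ consider functions $F_{v,a}\in[0,\tau]$ $(a\in A)$ with a common scope, where $|A|\le3^n$. Suppose that each of these scopes meets those of at most $\Delta$ bad events, where $q\Delta\le\eta/10$, and that the scope of each $v$ meets those of at most $\Gamma$ elements of $V$.

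Then with positive probability no bad event occurs. Conditioned on this,
\begin{enumerate}[label=(\roman*)]
\item the mean of any nonnegative function with the scope of some $v$ increases by a factor of at most $1+\eta$;
\item with probability $1-o(1)$ we have $\sum_vF_{v,a}\le(1+\eta)^2\big(\sum_v\EE F_{v,a}+n^2\Gamma\tau\big)$ for all $a\in A$, where $\EE$ is the unconditioned mean.
\end{enumerate}
\end{lem}

\begin{proof}
Since $q\le2q(1-2q)^\Delta$, the Local Lemma applies. Moreover, the conditioning increases the probability of an event whose scope meets those of $j$ bad events by a factor of at most $(1-2q)^{-j}$; see \cite[Theorem~1.1]{HSS}. The same holds for means of nonnegative functions. As $(1-2q)^{-\Delta}\le1+\eta$, we get~(i).

For (ii) put $m=n^2$ and expand $(\sum_vF_{v,a})^m$. In each product replace by $\tau$ every factor whose scope meets that of an earlier factor. There are at most $m\Gamma$ choices for such a factor, and the remaining factors have disjoint scopes. So the conditional $m$th moment is at most $(1+\eta)^m(\sum_v\EE F_{v,a}+m\Gamma\tau)^m$. By Markov's inequality, (ii) fails with probability at most $3^n(1+\eta)^{-m}$.
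\end{proof}

\section{Frames}\label{sec:frames}

Until the end of Section~\ref{sec:proof}, let $G$ be as in Theorem~\ref{thm:main}. We may assume that $\eps\le\frac1{10}$ and $|X|=C2^n$. We may also assume that $n$ is large. Indeed, for bounded $n$ we can enlarge $C$ until $2^{n-1}$ vertices of $X$ have the same neighbourhood.

\subsection{Constants and cells}

Put
\[
p=\tfrac12+\eps,\qquad \kappa=\log(1/p)\le\log2-\eps,\qquad\gamma=\eps/6.
\]
Choose $\rho\le\frac1{200}$ and $\eta$ sufficiently small in terms of $\eps$, and then $C$ sufficiently large. The constants hidden in $O(\eta)$ are absolute. All other asymptotic notation refers to $n\to\infty$. Let $L=\lceil\log n\rceil$ and
\[
K_0=L^5,\quad K_1=L^8,\quad K=L^{10},\quad k=L^{12},\quad M=\lceil Kk/\eta\rceil,\quad\lambda=n^{10}.
\]
An odd vertex will see at most $K$ centres, and each centre will carry a $k$-tuple.

We use levels $i=0,\dots,49$. Put $d_0=100$, $t_0=\lceil\eta^{-3}\rceil$ and $D_0=\sqrt L$. For $i\ge1$ put
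\[
d_i=100\lfloor\sqrt L\rfloor^{i-1},\qquad t_i=\lfloor\eta d_{i-1}L/20\rfloor,\qquad D_i=t_{i-1}/\eta.
\]
Let $q_i=\frac{\eta}{10}(5t_i)^{-d_i}$. The sequences $d_i$ and $t_i$ are nondecreasing, $d_i\le\eta t_i$, and
\begin{equation}\label{eq:const}
\begin{gathered}
e^{t_{i+1}/\eta}\le n^{d_i/10},\qquad \eta t_it_{i+1}\ge2d_{i+1}L,\qquad D_i=o(t_{i+1}),\\
\log(1/q_{i+1})=O(d_{i+1}\log L)=o(t_{i+1}).
\end{gathered}
\end{equation}
We abbreviate $d=d_{49}=\Theta(L^{24})$ and $t=t_{49}=\Theta(L^{24.5})$. Note that $M+D_{49}=o(t)$.

Let $h_{49}=2d+3$ and $h_i=2t_{i+1}h_{i+1}$. These numbers are polylogarithmic in $n$, so there is a common multiple $\ell\in[n^{1/5},2n^{1/5}]$ of all $t_ih_i$. Let $\TT=\ZZ_\ell^d$ be the torus with its graph metric.

For $0\le j<t_i$, cut each of the first $d_i$ coordinates into intervals of length $t_ih_i$, one of which starts at $jh_i$, and leave the other coordinates uncut. This gives $t_i$ tilings of $\TT$, whose tiles we call the \emph{cells of level $i$}. Let $A_i(\xi)$ be the set of the $t_i$ such cells containing $\xi$. An interval with at most $h_i$ points is cut in at most one tiling, which gives the following.

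\begin{fact}\label{fact:box}
A box whose first $d_i$ sides have at most $h_i$ points is contained in at least $t_i-d_i\ge(1-\eta)t_i$ cells of level $i$.
\end{fact}

\subsection{Constructing the frames}

Below, $\Lambda_Y$ denotes a number of the form $(1+O(\eta))/p$, and $\Lambda_X\ge1$ denotes a constant depending only on $\eps$ and $\eta$. Both may change from one level to the next.

\begin{defi}[frame]
Let $(Z,Z')=(X,Y)$ if $i$ is even and $(Z,Z')=(Y,X)$ otherwise. A \emph{frame of level $i$} consists of independent random labels $x_a\in Z$ with laws $\beta_a$, one for each cell $a$ of level $i$, and measures $\mu_\xi$ on $Z'$ for $\xi\in\TT$. Each $\mu_\xi$ is a function of the set $A_i(\xi)$ and its labels, and the following hold.
\begin{enumerate}[label=(F\arabic*)]
\item $\beta_a\preceq e^{D_i}$ for all $a$, and $\avg_a\beta_a\preceq\Lambda_Z$.
\item Either $\mu_\xi=0$, or $\mu_\xi$ is a probability measure on the common neighbourhood of the labels of $A_i(\xi)$ with $\mu_\xi\preceq e^{t_i/\eta}$ and $D(\mu_\xi)\le(\kappa+O(\eta))t_i$.
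\item $\PP[\mu_\xi=0]\le q_i$ for all $\xi$, and $\avg_\xi\EE\mu_\xi\preceq\Lambda_{Z'}$.
\end{enumerate}
\end{defi}

A function of the labels is \emph{local at $\xi$} if it depends only on the cells that meet the box $\xi+[-h_i,h_i]^d$. The next lemma lets us fix the labels of a frame.

\begin{lem}\label{lem:fix}
Consider a frame of level $i$. For $W\in\{X,Y\}$ and $\xi\in\TT$ let $\nu^W_\xi\preceq n^{d_i/10}$ be a measure on $W$ that is local at $\xi$, and suppose $\avg_\xi\EE\nu^W_\xi\preceq\Lambda_W$. Let $\mathcal F$ be a family of nonnegative functions, each local at some point, with $\sum_{F\in\mathcal F}\EE F=o(1)$. Then there is an outcome of the labels such that all $\mu_\xi$ are nonzero, all $F\in\mathcal F$ are at most $1$, and $\avg_\xi\nu_\xi^W\preceq(1+3\eta)\Lambda_W$ for both $W$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:loads} with $V=\TT$, the functions $\hat\nu_\xi^W(\cdot)/|\TT|$, and one bad event $\{\mu_\xi=0\}$ for each distinct set $A_i(\xi)$. In each of the first $d_i$ coordinates, the cells relevant to $\xi$ stay within distance $2t_ih_i$ of $\xi$. So we can take $\Delta=(5t_i)^{d_i}$ and $\Gamma=(9t_ih_i/\ell)^{d_i}|\TT|\le n^{-d_i/6}|\TT|$. Then $n^2\Gamma\tau\le n^{2-d_i/15}=o(1)$. Part~(ii) deals with the measures, and part~(i) and Markov's inequality deal with $\mathcal F$.
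\end{proof}

\begin{lem}\label{lem:frames}
There is a frame of level $i$ for every $0\le i\le49$.
\end{lem}

\begin{proof}
\emph{Level $0$.} Choose $\eps'$ sufficiently small in terms of $\eta$. By the bipartite form of the Regularity Lemma (see~\cite{KS}), each of $X$ and $Y$ splits into parts of almost equal size such that all but an $\eps'$-fraction of the pairs of parts are $\eps'$-regular. The number of parts is bounded in terms of $\eps'$ alone. Hence there is a part $X'$ of $X$ whose irregular partners cover at most $2\eps'|Y|$ vertices. Let every $\beta_a$ be uniform on $X'$. Then (F1) holds.

Let $Y_j$ $(j\in J)$ be the parts of $Y$ that form with $X'$ a regular pair of density $\delta_j\ge\eta$. By the degree condition, $p'=\sum_j\delta_j|Y_j|/|Y|\ge p-2\eta$. Give $j$ the weight $w_j=\delta_j|Y_j|/(p'|Y|)$. Let $Y_j'$ be the set of vertices in $Y_j$ with at most $(\delta_j+\eps')|X'|$ neighbours in $X'$. Call $j$ \emph{rich} if the $t_0$ labels of $A_0(\xi)$ have at least $(1-\eta)\delta_j^{t_0}|Y_j|$ common neighbours in $Y_j'$. By regularity this has probability at least $1-t_0\eps'$. So the rich indices have total weight at least $1-\eta$ with probability at least $1-t_0\eps'/\eta\ge1-q_0$.

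If this fails, put $\mu_\xi=0$. Otherwise let $\mu_\xi$ choose a rich $j$ with probability proportional to $w_j$, and then a uniform common neighbour in $Y_j'$. On these common neighbours
\[
\hat\mu_\xi\le(1-\eta)^{-2}\delta_j^{1-t_0}/p'\le3\delta_j^{-t_0}\le e^{t_0/\eta}.
\]
Jensen's inequality gives $\sum_jw_j\log(1/\delta_j)\le\log(1/p')$, and (F2) follows. A vertex of $Y'_j$ is a common neighbour with probability at most $(\delta_j+\eps')^{t_0}\le(1+\eta)\delta_j^{t_0}$, which gives (F3).

\smallskip
\emph{From level $i$ to level $i+1$.} Let $x=(x_a)$ be the labels of a frame of level $i$, and write the last bound in (F2) as $\kappa_0t_i$. For a cell $b$ of level $i+1$ put $\beta'_b=\avg_{\xi\in b}\mu_\xi$, provided that all these $\mu_\xi$ are nonzero. Given $x$, draw labels $y_b$ from the laws $\beta'_b$ independently.

Fix $\xi$ and let $B=A_{i+1}(\xi)$. Let $\cG_B$ be the event that all $y_b$ with $b\in B$ are defined and
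\[
\sum\nolimits_{b\in B}\log\hat\beta'_b(y_b)\le(\kappa_0+\eta)t_it_{i+1}.
\]
Suppose that $x$ makes all $\mu_\xi$ nonzero. By convexity and~\eqref{eq:plus}, the positive part of each summand is at most $t_i/\eta$ and has mean at most $\kappa_0t_i+1$. So Hoeffding's inequality gives
\begin{equation}\label{eq:hoef}
\PP[\overline{\cG_B}\mid x]\le\exp(-\eta^4t_{i+1}/2)\le q_{i+1}/2.
\end{equation}

Call $y\in(Z')^B$ \emph{likely} if $\PP[\cG_B,\ y_B=y]\ge e^{-\eta t_it_{i+1}}|Z'|^{-t_{i+1}}$, where the probability is over all labels of both levels. Then
\begin{equation}\label{eq:unlikely}
\PP[\cG_B,\ y_B\text{ is not likely}]\le e^{-\eta t_it_{i+1}}.
\end{equation}
Let $I\subseteq A_i(\xi)$ be the set of cells that contain every cell of $B$. By Fact~\ref{fact:box}, $|I|\ge(1-\eta)t_i$. For $a\in I$ and $b\in B$, the label $y_b$ is adjacent to $x_a$. For likely $y$, Bayes' rule shows that the law of $x_I$ given $\cG_B$ and $y_B=y$ is at most $e^{(\kappa_0+2\eta)t_it_{i+1}}\prod_{a\in I}\beta_a$. Let $\sigma_y$ be the average of its $|I|$ marginals. It is supported on the common neighbourhood of $y$, and
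\[
D(\sigma_y)\le D_i+(\kappa_0+2\eta)t_it_{i+1}/|I|\le(\kappa+O(\eta))t_{i+1}.
\]
By~\eqref{eq:plus} and Markov's inequality, the set where $\hat\sigma_y\le\frac12e^{t_{i+1}/\eta}$ has $\sigma_y$-measure at least $1-\eta$. If $\cG_B$ holds and $y=y_B$ is likely, let $\mu'_\xi$ be $\sigma_y$ conditioned on this set. Otherwise let $\mu'_\xi=0$. Using~\eqref{eq:plus} again, we see that $\mu'_\xi$ satisfies (F2). Averaging a conditional law gives back the original law, so
\[
\EE\mu'_\xi\le(1-\eta)^{-1}\avg_{a\in I}\beta_a\le(1-\eta)^{-2}\avg_{a\in A_i(\xi)}\beta_a.
\]
Hence $\avg_\xi\EE\mu'_\xi\preceq(1-\eta)^{-2}\Lambda_Z$.

Now fix $x$ by applying Lemma~\ref{lem:fix} to the measures $\mu_\xi$ and $\EE[\mu'_\xi\mid x]$ and the functions
\[
2q_{i+1}^{-1}\,\PP[\cG_B,\ y_B\text{ is not likely}\mid x].
\]
There are at most $\ell^{d_{i+1}}$ sets $B$, so the means of these functions sum to $o(1)$ by~\eqref{eq:const} and~\eqref{eq:unlikely}. For this $x$, the labels $y_b$ and the measures $\mu'_\xi$ form a frame. Indeed, (F1) holds because $\avg_b\beta'_b=\avg_\xi\mu_\xi$, and (F3) follows from~\eqref{eq:hoef} and the choice of $x$.
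\end{proof}

From now on we use only the frame of level $49$. Its labels lie in $Y$. We call them $y=(y_a)$ and write $A(\xi)=A_{49}(\xi)$. Write the last bound in (F2) as $\kappa_0t$. If $\mu_\xi\ne0$, then by~\eqref{eq:plus} the set where $\log\hat\mu_\xi\le(\kappa_0+\eta)t$ has measure at least $\eta$. Let $\alpha_\xi$ be $\mu_\xi$ conditioned on this set. Then
\begin{equation}\label{eq:alpha}
\alpha_\xi\le\mu_\xi/\eta\qquad\text{and}\qquad\alpha_\xi\preceq e^{\kappa_1t},\quad\text{where }\kappa_1=\kappa+O(\eta).
\end{equation}
If $\mu_\xi=0$, let $\alpha_\xi$ be the point mass on a dummy symbol.

\section{Centres}\label{sec:centres}

\subsection{Candidate measures for the odd vertices}

A \emph{team at $\xi\in\TT$} is a nonempty set $S$ of size at most $K$, in which each $z\in S$ has a \emph{home} $\xi_z\in\TT$ within distance $d+1$ of $\xi$. Draw the labels $y$ of the frame. Then give each $z$ a tuple $x_z$ of $k$ samples from $\alpha_{\xi_z}$, all drawn independently. Let $I\subseteq A(\xi)$ be the set of cells that contain the ball of radius $d+1$ around $\xi$. By Fact~\ref{fact:box}, $|I|\ge(1-\eta)t$.

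The next lemma produces a random common neighbour of all the tuples which reveals only about $\kappa k$ nats of information about each one.

\begin{lem}\label{lem:team}
There is an event ``$S$ is \emph{good}'', determined by $y_I$ and $x_S$, such that
\[
\PP[S\text{ is not good and $x_S$ contains no dummy}]\le e^{-\eta^2kt/3}.
\]
If $S$ is good, then $y_I$ and $x_S$ determine a probability measure $\omega_S$ on $I\times Y$, with $Y$-marginal $\bar\omega_S$. Putting $\bar\omega_S=0$ otherwise, we have the following.
\begin{enumerate}[label=(\alph*)]
\item $\bar\omega_S$ is supported on the common neighbourhood of all entries of $x_S$. Moreover $\bar\omega_S\preceq e^{t/2}$ and $\EE\bar\omega_S\le(1+O(\eta))\avg_{a\in A(\xi)}\beta_a$.
\item If $S$ is good and $z\in S$, then there is a cost function $c_z\colon I\to[0,2M]$, whose mean under $\omega_S$ is at most $\kappa_2k$ with $\kappa_2=\kappa+O(\eta)$, such that
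\[
\omega_S(a,b)\le e^{c_z(a)}\nu_z(a,b)\qquad\text{for all }(a,b)\in I\times Y.
\]
Here $\nu_z$ is a probability measure determined by $y_I$ and $x_{S\setminus\{z\}}$.
\end{enumerate}
\end{lem}

\begin{proof}
Order $I$. For $a\in I$ let $P_a$ be the law of $y_a$ given $x_S$ and the earlier labels in $I$. For $z\in S$ define $P_{a,z}$ in the same way, but without conditioning on $x_z$. We add an index $z=0$, for which we condition on no tuple at all, so that $P_{a,0}=\beta_a$. For $b$ in the support of $P_a$ put $r_{a,z}(b)=\log(P_a(b)/P_{a,z}(b))$, and write $r_{a,z}=r_{a,z}(y_a)$.

The \emph{type} of $b$ at $a$ is the vector with entries $\min\{\lceil r_{a,z}(b)^+\rceil,M+1\}$ for $z\in S\cup\{0\}$. There are at most $\Theta=(M+2)^{K+1}=e^{o(k)}$ types. Let $\theta_a$ be the $P_a$-probability of the type of $y_a$. Put $\zeta=\eta^2kt/2$. We call $S$ good if $x_S$ contains no dummy and
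\begin{gather}
\sum\nolimits_ar_{a,z}\le\kappa_1kt+\zeta\quad(z\in S),\qquad\sum\nolimits_ar_{a,0}\le K\kappa_1kt+\zeta,\label{eq:good1}\\
\sum\nolimits_ar_{a,z}^-\le t+\zeta\quad(z\in S\cup\{0\}),\qquad\sum\nolimits_a\log(1/\theta_a)\le t\log\Theta+\zeta.\label{eq:good2}
\end{gather}
For $z\in S$, the chain rule and Bayes' rule give
\[
\exp\Big(\sum\nolimits_ar_{a,z}\Big)=\frac{\PP[y_I\mid x_S]}{\PP[y_I\mid x_{S\setminus\{z\}}]}=\frac{\PP[x_z\mid y_I,x_{S\setminus\{z\}}]}{\PP[x_z\mid x_{S\setminus\{z\}}]}.
\]
If $x_z\in X^k$, then the last numerator is at most $e^{\kappa_1kt}|X|^{-k}$ by~\eqref{eq:alpha}. The probability that $x_z\in X^k$ and the last denominator is below $e^{-\zeta}|X|^{-k}$ is at most $e^{-\zeta}$. The same argument, applied to all of $x_S$, covers $z=0$. Given $x_S$ and the earlier labels, $\exp(r_{a,z}^-)$ has mean at most $2$ and $1/\theta_a$ has mean at most $\Theta$. By Markov's inequality for the products, each inequality in~\eqref{eq:good2} fails with probability at most $e^{-\zeta}$. The total is at most $(2K+3)e^{-\zeta}\le e^{-\eta^2kt/3}$.

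Suppose that $S$ is good. Then $\sum_ar^+_{a,z}\le(\kappa_1+\eta)kt$ for $z\in S$, and $\sum_ar^+_{a,0}\le Kkt$. Call $a$ \emph{usable} if $r_{a,z}\le M$ for all $z\in S\cup\{0\}$ and $\theta_a\ge e^{-\eta k}$. At most $2Kkt/M\le2\eta t$ cells violate the first condition, and at most $\eta t$ violate the second. So at least $(1-4\eta)t$ cells are usable.

Let $\omega_S$ choose a usable $a$ uniformly, and then choose $b$ from $P_a$ conditioned on having the type of $y_a$. For usable $a$ and all $z\in S\cup\{0\}$ we have
\[
\omega_S(a,b)\le e^{c_z(a)}P_{a,z}(b)/|I|,\qquad\text{where }c_z(a)=\lceil r_{a,z}^+\rceil+\eta k+1.
\]
Setting $c_z(a)=0$ for the other cells, we obtain (b). The case $z=0$ gives $\bar\omega_S\preceq e^{2M+D_{49}}\le e^{t/2}$. Every $a\in I$ contains all homes, so $P_a$ is supported on common neighbours of $x_S$ by (F2). Finally, $P_a$ conditioned on the type of $y_a$ is a conditional law of $y_a$, so its mean is $\beta_a$. Therefore $\EE\bar\omega_S\le\sum_{a\in I}\beta_a/((1-4\eta)t)$.
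\end{proof}

\subsection{Sites and random centres}

The \emph{sites} are the elements of $\TT\times\ZZ_2^{\,n-d\lfloor\sqrt n\rfloor}$, with the graph metric $|s-s'|$ of this product. There are at most $2^n$ sites, and each has at most $n$ neighbours. Let $\xi(s)$ be the $\TT$-component of $s$.

We define a map $\pi$ from $Q_n$ to the sites. It replaces each of $d$ disjoint blocks of $\lfloor\sqrt n\rfloor$ coordinates by its sum modulo $\ell$, and keeps the other coordinates. Adjacent vertices are mapped to adjacent sites. By Fourier inversion, a random block sum takes each value with probability $1/\ell\pm\exp(-\Omega(\sqrt n/\ell^2))$. Hence, for a uniformly random vertex $v$ of either parity,
\begin{equation}\label{eq:uniform}
\PP[\xi(\pi(v))=\xi]=(1+o(1))/|\TT|\qquad\text{for all }\xi\in\TT.
\end{equation}

For a site $o$ and an integer $R\ge0$ put $w(o,R)=(1-\rho)\rho^R/\sum_s\rho^{|s|}$. The pair $(o,R)$ \emph{touches} $s$ if $|s-o|\le R+2$. It \emph{serves} $s$ if $|s-o|\le R\le20\rho n$ and $|\xi(s)-\xi(o)|\le d$.

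\begin{fact}\label{fact:w}
The pairs serving a site have total weight between $\frac12$ and $1$. The pairs touching both $s$ and $s'$ have total weight at most $\rho^{-2}e^{-|s-s'|}$.
\end{fact}

\begin{proof}
On the pairs with $|s-o|\le R$, the weights form a probability distribution. Under it, the coordinates of $o-s$ are independent with mean size at most $3\rho$, and $R-|s-o|$ has mean at most $1$. So the first claim follows from Markov's inequality.

The second weight is at most $\rho^{-2}\sum_o\rho^{(|s-o|+|s'-o|)/2}/\sum_o\rho^{|o|}$, and this quotient factorises over the coordinates. A coordinate in which $s$ and $s'$ agree contributes $1$. Suppose that they are at distance $x\ge1$ in a coordinate. At most four values are at distance $j$ from the nearer of the two (only two if $j=0$), and each contributes at most $\rho^{\max\{x/2,j\}}$. So the factor is at most $(2x+3)\rho^{x/2}\le(5\sqrt\rho)^x\le e^{-x}$.
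\end{proof}

The \emph{centres} are the points of a Poisson process. For each site $o$, each $R\le20\rho n$ and each \emph{colour} $j\in[n]$, the number of centres with these data has mean $\lambda w(o,R)$. Such a centre $z$ has home $\xi_z=\xi(o)$, and it touches and serves the same sites as $(o,R)$. Given $y$, each centre independently receives a tuple $x_z$ with law $\alpha_{\xi_z}^k$. Independently of this, it is \emph{active} with probability $K_0/\lambda$.

A centre is \emph{near} $s$ if it serves a site within distance $1$ of $s$. It then touches all sites within distance $1$ of $s$, and its home is within distance $d+1$ of $\xi(s)$. So every nonempty set of at most $K$ centres near $s$ is a team at $\xi(s)$. We call it \emph{bad at $s$} if it is not good.

\subsection{The selection algorithm}

Two sites are \emph{linked} if their distance is at most $2$. In this subsection paths, components, diameters and $\dist$ refer to the graph of linked sites. Put $g_0=\lfloor\log_2(\rho n)\rfloor<2L$.

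\medskip\noindent\textsc{Marking.}
At each site $s$ choose a maximal family of pairwise disjoint bad teams, and \emph{mark} all their centres at $s$. Use a fixed rule that looks only at the centres near $s$ and ignores which are active. A centre is \emph{eligible} for $s$ if it serves $s$ and is not marked at any site within distance $1$ of $s$. The site $s$ is \emph{$j$-blocked} if it has no active eligible centre of colour $j$, or if it is touched by more than $K_1$ active centres of colour $j$.

\smallskip\noindent\textsc{First round.}
Every site $s$ that is not $1$-blocked selects a uniformly random active eligible centre $z(s)$ of colour $1$. Among the remaining sites, abandon all components of diameter at least $2^{g_0}$.

\smallskip\noindent\textsc{Later rounds.}
For $g=g_0-1,\dots,0$ treat each component $U$ of the remaining sites as follows. Take the least colour $j\ge2$ such that the $j$-blocked sites of $U$ form components of diameter less than $2^g$; if $g=0$, require that there are no such sites. Every site $s\in U$ that is not $j$-blocked selects an active eligible centre $z(s)$ of colour $j$. If there is no such colour, abandon $U$.

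\medskip
Suppose that all sites within distance $1$ of $s$ select a centre. Let $J(s)$ be the set of colours they use. Let $S(s)$ be the set of all active centres near $s$ that have a colour in $J(s)$ and are not marked at $s$. It contains all the centres selected by these sites. The sites are pairwise linked, so they use at most one colour per round. Hence $|J(s)|\le2L$ and $|S(s)|\le2LK_1\le K$. By the maximality of the marked family, \emph{the team $S(s)$ is good}.

Call a site \emph{typical} if, in each colour, it has at least $\lambda/4$ eligible centres and is touched by at most $2\rho^{-2}\lambda$ centres.

\begin{lem}\label{lem:select}
Fix $y$ such that at each site the expected number of bad teams is at most $1$.
\begin{enumerate}[label=(\roman*)]
\item With probability $1-o(1)$, every site is typical and selects a centre.
\item Condition on the centres and their tuples, and suppose that $s$ is typical. Then $\PP[z(s)=z]\le4/\lambda$ for each centre $z$ of colour $1$, and $\PP[z(s)=z]\le1/(n\lambda)$ for every other centre.
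\end{enumerate}
\end{lem}

\begin{proof}
The first bound in (ii) holds by symmetry among the eligible centres. A centre of another colour is selected only if it is active and $s$ is $1$-blocked. These events are independent, with probabilities $K_0/\lambda$ and at most $2e^{-K_0/4}$. This proves (ii).

By the moment formula for Poisson processes, the expected number of families of $n$ disjoint bad teams at a site is at most $1/n!$. So with probability $1-o(1)$ at most $nK$ centres are marked at each site. Fact~\ref{fact:w} and Chernoff's bound then show that with probability $1-o(1)$
\begin{equation}\label{eq:pool}
\text{all sites are typical, and any $s,s'$ with $|s-s'|\ge20L$ share at most $n$ serving centres.}
\end{equation}

To rule out large components we use the following witnesses. A \emph{skeleton of order $0$} is a single site. A \emph{skeleton of order $g+1$} is a skeleton of order $g$ starting at some $s_0$, followed by a second skeleton of order $g$ which starts at distance exactly $2^g$ from $s_0$ and stays at distance at least $2^g$ from $s_0$. Here distances are measured by $\dist$.

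A path from $s_0$ to a site at distance at least $2^g$ contains a skeleton of order $g$ starting at $s_0$. This follows by induction, starting the second half at the last site of the path at distance $2^{g-1}$ from $s_0$. Let $g\le g_0$ and $T=2^g$. A further induction shows that there are $\exp(O(L^2T))$ skeletons $(s_0,\dots,s_{T-1})$ starting within distance $2T$ of a given site, and that $\dist(s_0,s_i)\le i$. So a site $s_i$ of the first half is at distance at least $T/2-i$ from the whole second half. Applying this at each of the $g$ scales gives
\begin{equation}\label{eq:frost}
|\{i<i':\dist(s_i,s_{i'})\le x\}|\le2Lx\qquad\text{for all $i'$ and all $x\ge0$.}
\end{equation}

Fix a skeleton and a colour $j$. We say that the skeleton is \emph{crowded} if at least half of its sites are touched by more than $K_1$ active centres of colour $j$. It is \emph{bare} if at least half of its sites have no active eligible centre of colour $j$.

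Let $m(o,R)$ be the number of sites of the skeleton touched by $(o,R)$. If the touched sites are within distance $x$ of the last of them, then $m(o,R)\le1+2Lx$ by~\eqref{eq:frost}. We group the pairs by the last touched site and the touched site farthest from it. Fact~\ref{fact:w} and~\eqref{eq:frost} give
\[
\sum_{o,R}w(o,R)\big(e^{m(o,R)/(4L)}-1\big)\le2\rho^{-2}\sum_{i'}\Big(1+\sum_{i<i'}e^{-\dist(s_i,s_{i'})/2}\Big)\le10\rho^{-2}LT.
\]
The active centres of colour $j$ form a Poisson process of intensity at most $K_0w$. By the exponential Markov inequality, the skeleton is crowded with probability at most
\[
\exp\big(10\rho^{-2}LK_0T-K_1T/(8L)\big)\le e^{-K_0T}.
\]

Now condition on centres and tuples satisfying~\eqref{eq:pool}. By~\eqref{eq:frost}, any set of at least half the sites of the skeleton contains $T/(100L^2)$ sites at pairwise distance more than $20L$. Each of these has at least $\lambda/4-nT\ge\lambda/8$ eligible centres of colour $j$ that serve none of the others. So the skeleton is bare with conditional probability at most $2^T\exp(-K_0T/(800L^2))$.

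Fix a site $s$ and $g\le g_0$, and consider all skeletons of order $g$ starting within distance $2T$ of $s$. As $K_0=L^5$, the probability that one of them is crowded in colour $j$ is at most $e^{-L^2T}$. These events are independent for different $j$. The same holds for bare skeletons, under the conditioning. So, for each of the two defects, the probability that it occurs in at least $n/3$ colours is at most $2^ne^{-L^2n/3}$.

By a union bound, with probability $1-o(1)$ there is for all $s$ and $g$ a colour $j\ge2$ such that none of these skeletons consists of $j$-blocked sites. Moreover, since $2^{g_0}\ge\rho n/2$, with probability $1-o(1)$ no skeleton of order $g_0$ consists of $1$-blocked sites. Then nothing is abandoned in the first round. A component $U$ treated in round $g$ has diameter less than $2^{g+1}$, so the colour provided for any $s\in U$ is suitable. No sites remain after round $0$.
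\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We fix first the labels of the frame, then the centres, and finally the images of the odd vertices. Throughout, $u$ denotes an odd and $v$ an even vertex of $Q_n$. Put $S_u=S(\pi(u))$ and $\omega_u=\omega_{S_u}$ whenever this team is defined.

\subsection{The load on \boldmath$Y$}

The team $S(s)$ depends on the tuples, so Lemma~\ref{lem:team}(a) does not apply to it directly. We compare it with teams that do not. For $J\subseteq[n]$ let $S^J$ be the set of all active centres near $s$ with a colour in $J$. Let $\mathcal E_s$ be the event that some site within distance $1$ of $s$ is served by no active centre of colour $1$, or is touched by more than $K_1$ of them. Then $\PP[\mathcal E_s]\le e^{-K_0/3}$. Put
\[
\Omega_s=\bar\omega_{S^{\{1\}}}+\one[\mathcal E_s]\sum_{|J|\le2L}\bar\omega_{S^J},
\]
where sets that are not teams contribute $0$. If $S(s)$ is defined and nothing is marked at any site within distance $2$ of $s$, then $\bar\omega_{S(s)}\le\Omega_s$.

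The sum has $e^{O(L^2)}$ terms. The event $\mathcal E_s$ and the sets $S^J$ depend only on the centres and on which are active. Conditioning on these data and applying Lemma~\ref{lem:team}(a), we get
\[
\Omega_s\preceq e^t\qquad\text{and}\qquad\EE\Omega_s\le(1+O(\eta))\avg_{a\in A(\xi(s))}\beta_a.
\]
Let $F_s$ be $e^{3t}$ times the expected number, given $y$, of bad teams at $s$ without a dummy. The expected number of teams near $s$ is $e^{O(KL)}$, so
\[
\EE F_s\le\exp(3t+O(KL)-\eta^2kt/3)=o(1/|\TT|).
\]
By translation invariance, $F_s$ and $\EE[\Omega_s\mid y]$ depend on $s$ only through $\xi(s)$, and they are local at this point. So Lemma~\ref{lem:fix} and~\eqref{eq:alpha} let us fix $y$ such that no dummies occur, the expected number of bad teams at each site is at most $e^{-3t}$, and
\begin{equation}\label{eq:fixed}
\avg_\xi\alpha_\xi\preceq2\Lambda_X/\eta,\qquad\avg_s\EE[\Omega_s\mid y]\preceq(1+O(\eta))/p.
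\end{equation}
From now on $y$ is fixed. Let $\mathcal P$ denote the centres together with their tuples, their activations and the random choices of the algorithm. We regard $\mathcal P$ as a family of independent variables, one for each site.

The choice of $z(s)$ depends only on the variables within distance $22\rho n+O(1)$ of $s$, because large components are abandoned. So every quantity that we attach to a cube vertex has its scope within distance $23\rho n$ of the image of that vertex under $\pi$. By the choice of $\rho$, each such scope meets at most
\begin{equation}\label{eq:Gamma}
2^{d\sqrt n}\sum_{i\le46\rho n}\binom ni\le2^{\gamma n/2}
\end{equation}
of these scopes. Apply Lemma~\ref{lem:loads}, without bad events, to the measures $\Omega_{\pi(u)}$. By~\eqref{eq:uniform} and~\eqref{eq:fixed}, with probability $1-o(1)$ we have $\sum_u\Omega_{\pi(u)}\le(1+O(\eta))/(2p)$. By Markov's inequality, with probability $1-o(1)$ at most $2^ne^{-t}$ vertices $u$ have a mark within distance $2$ of $\pi(u)$. Their measures $\bar\omega_u$ sum to at most $e^{-t/2}$. Together with Lemma~\ref{lem:select}, this shows that with probability $1-o(1)$
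\begin{enumerate}[label=(P\arabic*)]
\item all sites are typical, all $\omega_u$ are defined, and $\sum_u\bar\omega_u\le1-\eps$.
\end{enumerate}

\subsection{Candidate measures for the even vertices}

For the moment we ignore collisions. Given $\mathcal P$, draw pairs $(a_u,f(u))$ from the laws $\omega_u$ independently. Fix $v$ and put $z=z(\pi(v))$. Let $c_{u,z}$ and $\nu_{u,z}$ be given by Lemma~\ref{lem:team}(b) for the team $S_u$. Let $\cG_v$ be the event that $\pi(v)$ is typical, all $S_u$ with $u\in N(v)$ are defined, and
\[
\sum\nolimits_{u\in N(v)}c_{u,z}(a_u)\le(\kappa_2+\eta)kn.
\]
If $\mathcal P$ satisfies (P1), then Hoeffding's inequality gives
\begin{equation}\label{eq:cost}
\PP[\overline{\cG_v}\mid\mathcal P]\le\exp\big(-\eta^2k^2n/(2M^2)\big)\le e^{-n^{0.9}}.
\end{equation}

For $\mathbf b\in Y^{N(v)}$ let $\sigma_{\mathbf b}$ be the law of a uniformly random entry of $x_z$, given only that $\cG_v$ holds and $f|_{N(v)}=\mathbf b$. In particular, we do not condition on $\mathcal P$. Since $z\in S_u$ for all $u\in N(v)$, this law is supported on the common neighbourhood of $\mathbf b$. The set $H_{\mathbf b}=\{x:\sigma_{\mathbf b}(x)>2^{-\gamma n}\}$ has size at most $2^{\gamma n}$. Call $\mathbf b$ \emph{spread} if $\sigma_{\mathbf b}(H_{\mathbf b})\le1-\gamma$.

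\begin{claim}\label{cl:spread}
$\PP[\cG_v,\ f|_{N(v)}\text{ is not spread}]\le e^{-\eps kn/2}$.
\end{claim}

\begin{proof}
Say that a tuple is \emph{trapped} by $\mathbf b$ if at least $(1-2\gamma)k$ of its entries lie in $H_{\mathbf b}$. If $\mathbf b$ is not spread, then by Markov's inequality $x_z$ is trapped with conditional probability at least $\frac12$. So it suffices to bound the probability that $\cG_v$ holds and $x_z$ is trapped by $f|_{N(v)}$.

Condition on the centres, but not on their tuples. We may assume that at most $n^{12}$ centres touch $\pi(v)$. Then there are $e^{O(KLn)}=e^{o(kn)}$ possibilities for $z$ and the teams $S_u$ with $u\in N(v)$. Fix one, and condition on all tuples except $x_z$. This determines the measures $\nu_{u,z}$. Whatever the value of $x_z$, the probability that this possibility occurs, $\cG_v$ holds and the neighbours of $v$ draw given pairs $(a_u,b_u)$ is at most
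\[
e^{(\kappa_2+\eta)kn}\prod\nolimits_{u\in N(v)}\nu_{u,z}(a_u,b_u).
\]
By~\eqref{eq:alpha}, the tuples trapped by a given $\mathbf b$ have total probability at most $2^k(e^t2^{\gamma n-n})^{(1-2\gamma)k}$. Summing over $x_z$, the pairs and the possibilities, we obtain the bound
\[
\exp\Big(kn\big(\kappa+O(\eta)-(1-3\gamma)\log2+o(1)\big)\Big).
\]
As $\kappa\le\log2-\eps$ and $\gamma=\eps/6$, this is at most $\frac12e^{-\eps kn/2}$.
\end{proof}

If $\cG_v$ holds and $\mathbf b=f|_{N(v)}$ is spread, let $\varphi_v$ be $\sigma_{\mathbf b}$ conditioned on $X\setminus H_{\mathbf b}$. Otherwise let $\varphi_v=0$. Thus $\varphi_v\le2^{-\gamma n}/\gamma$, and $\varphi_v$ is a function of $\mathcal P$ and the pairs drawn by the neighbours of $v$. Moreover, $\gamma\EE\varphi_v(x)$ is at most the probability that $\cG_v$ holds and a random entry of $x_z$ equals $x$. Summing Lemma~\ref{lem:select}(ii) over the centres gives
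\[
\EE\varphi_v\le\frac5\gamma\sum_{(o,R)\text{ serving }\pi(v)}w(o,R)\,\alpha_{\xi(o)}.
\]
By translation invariance, \eqref{eq:uniform} and~\eqref{eq:fixed}, we get $\sum_v\EE\varphi_v\le6\Lambda_X/(\gamma\eta C)\le\frac1{100}$. This is where we need $C$ to be large.

We apply Lemma~\ref{lem:loads}, with the bound~\eqref{eq:Gamma}, to the measures $\EE[\varphi_v\mid\mathcal P]$. We also apply Markov's inequality to Claim~\ref{cl:spread} and use~\eqref{eq:cost}. It follows that we can fix $\mathcal P$ so that (P1) holds and
\begin{enumerate}[label=(P\arabic*),start=2]
\item $\sum_v\EE[\varphi_v\mid\mathcal P]\le\frac1{50}$, and $\PP[\varphi_v=0\mid\mathcal P]\le2e^{-n^{0.9}}$ for every $v$.
\end{enumerate}

\subsection{Removing collisions}

It remains to make $f$ injective while keeping the images in each neighbourhood $N(v)$ independent. Let $m=2^{n-\lceil\sqrt n\rceil}$ and split $Y$ at random into classes $Y_1,\dots,Y_m$. Since $\bar\omega_u\preceq e^{t/2}$, Chernoff's bound gives a partition with $|Y_j|\le2^{\sqrt n+2}$ and $\bar\omega_u(Y_j)\ge(1-n^{-2})/m$ for all $u$ and $j$. Let $\omega_u^j$ be $\omega_u$ conditioned on its second coordinate lying in $Y_j$. Then
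\[
\avg_j\omega_u^j\le(1+2n^{-2})\omega_u\qquad\text{and}\qquad\bar\omega_u^j\le e^t2^{-\sqrt n}.
\]

Choose classes $j_u\in[m]$ independently and uniformly. Write $\PP'$ and $\EE'$ for the experiment in which the pairs are drawn independently from the laws $\omega_u^{j_u}$. Averaged over the classes, the joint law of the pairs on $N(v)$ is at most twice the original one. Declare $v$ bad if two of its neighbours choose the same class, or if $\PP'[\varphi_v=0]>e^{-n^{0.8}}$. By (P2), this has probability at most $n^2/m+4e^{n^{0.8}-n^{0.9}}$. We apply Lemma~\ref{lem:loads} with $\Delta=\Gamma=2n^2$. By (P1) and (P2), it gives classes for which no $v$ is bad and
\[
\sum\nolimits_u\bar\omega_u^{j_u}\le1,\qquad\sum\nolimits_v\EE'\varphi_v\le\tfrac1{10}.
\]

For each $j$, Fact~\ref{fact:BvN} gives a random injection $f$ from $\{u:j_u=j\}$ to $Y_j$ with marginals $\bar\omega_u^j$. Add $a_u$ so that $(a_u,f(u))$ has law $\omega_u^j$. We do this independently for different $j$. The neighbours of each $v$ lie in distinct classes, so $\varphi_v$ has the same law as under $\PP'$.

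Apply Lemma~\ref{lem:loads} once more, with one variable for each class and the bad events $\{\varphi_v=0\}$. Each class is chosen by at most $2^{\sqrt n+2}$ vertices. So we can take $q=e^{-n^{0.8}}$, $\Delta=\Gamma=n^22^{\sqrt n+2}$ and $\tau=2^{-\gamma n}/\gamma$. We obtain an injection $f$ of the odd vertices into $Y$ such that each $\varphi_v$ is a probability measure on the common neighbourhood of $f(N(v))$, and $\sum_v\varphi_v\le1$. Fact~\ref{fact:BvN} now provides distinct images for the even vertices. This completes the embedding.\qed

\section{Optimality}\label{sec:opt}

In this section we prove Theorem~\ref{thm:lower}. For $S\subseteq V(Q_n)$, the \emph{boundary} of $S$ is the set of vertices in $S$ with a neighbour outside $S$. The \emph{cut graph} of $S$ consists of the edges leaving $S$.

\begin{lem}\label{lem:cut}
For every $0<a\le\frac12$ there is $c_0>0$ such that the following holds. If $a\le|S|/2^n\le1-a$ and the boundary of $S$ is an independent set, then the cut graph of $S$ has a subgraph of minimum degree at least $c_0n$.
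\end{lem}

The idea is to zoom in on the cut with a slowly varying weight, until cut edges have constant density.

\begin{proof}
We identify $V(Q_n)$ with $\ZZ_2^n$, with unit vectors $e_1,\dots,e_n$. Put
\[
\|\nabla g\|=\max_x\avg_i|g(x+e_i)-g(x)|.
\]
For $k\ge0$ let $Z_k$ be the sum of a Poisson number, with mean $k$, of uniformly random unit vectors. Let $F_k(x)=\PP[x+Z_k\in S]$.

A Poisson variable with mean $m$ and its shift by one are at total variation distance at most $1/(2\sqrt m)$. Applying this to the number of steps with direction in a set $A\subseteq[n]$, we get $|\sum_{i\in A}(F_k(x+e_i)-F_k(x))|\le n/(2\sqrt k)$. Taking the positive and the negative terms separately gives $\|\nabla F_k\|\le k^{-1/2}$. For a unit vector $e$ put
\[
G_{k,e}(x)=\min\{1-F_k(x),\,F_k(x+e)\},
\]
so that $\|\nabla G_{k,e}\|\le2k^{-1/2}$. A \emph{$(k,\alpha,\phi)$-witness} is a positive probability measure $\psi$ on $\ZZ_2^n$ such that $\|\nabla\log\psi\|\le\phi$ and $\psi(G_{k,e}\ge\alpha)\ge\frac12$ for some $e$.

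\begin{claim}\label{cl:zoom}
Let $\psi$ be a $(k,\alpha,\phi)$-witness with $k\ge1$. Let $0\le k'\le k$ and $0<\delta<\alpha\le\frac12$. Then some translate $\psi'$ of $\psi$ satisfies $\psi'(G_{k',e'}\ge\alpha-\delta)\ge\delta^2/(6k)$ for some $e'$.
\end{claim}

To see this, let $Z$ and $Z'$ be independent copies of $Z_{k-k'}$. Retracing the steps of $Z$, stepping along $e$, and then following the steps of $Z'$ gives a walk $z_0=Z,\dots,z_m=e+Z'$ with $m\ge1$ and $\EE m\le3k$. Let $x$ satisfy $G_{k,e}(x)\ge\alpha$. Since $F_k(x)=\EE F_{k'}(x+Z)$, each of the independent events
\[
1-F_{k'}(x+z_0)\ge\alpha-\delta\qquad\text{and}\qquad F_{k'}(x+z_m)\ge\alpha-\delta
\]
has probability at least $\delta$. If both occur, take the least $j\ge1$ with $F_{k'}(x+z_j)\ge\alpha-\delta$. As $\alpha\le\frac12$, we have $G_{k',z_j-z_{j-1}}(x+z_{j-1})\ge\alpha-\delta$. Hence
\[
\EE\sum_{j=1}^m\psi\big(\{x:G_{k',z_j-z_{j-1}}(x+z_{j-1})\ge\alpha-\delta\}\big)\ge\delta^2/2.
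\]
So some summand can be at least $\delta^2/(6k)$, which proves the claim.

Now let $k$ be large and $\delta=k^{-1/10}$, and suppose that there is a $(k^2,\alpha,\phi)$-witness with $2\delta<\alpha\le\frac12$. Claim~\ref{cl:zoom} gives $\psi'$ and $G=G_{k,e'}$ with $\psi'(G\ge\alpha-\delta)\ge k^{-3}$. Multiply $\psi'$ by
\[
\exp\big(3\delta^{-1}\log k\cdot\min\{G,\alpha-\delta\}\big)
\]
and normalise. Afterwards the set $\{G<\alpha-2\delta\}$ has at most the measure of $\{G\ge\alpha-\delta\}$. The quantity $\|\nabla\log\psi'\|$ increases by at most $6\delta^{-1}k^{-1/2}\log k\le\delta$. So we obtain a $(k,\alpha-2\delta,\phi+\delta)$-witness.

Put $k_j=k_0^{2^j}$, where $k_0=k_0(a)$ is large and $\sum_jk_j^{-1/10}\le a/8$. As $k\to\infty$ with $n$ fixed, $F_k$ tends to $|S|/2^n$. So for large $j$ the uniform measure is a $(k_j,3a/4,0)$-witness. Descending from $j$ to $0$, we find a $(k_0,a/2,1/8)$-witness. We apply Claim~\ref{cl:zoom} a last time, with $k'=0$ and $\delta=a/4$. This gives $e$ and a probability measure $\psi$ with $\|\nabla\log\psi\|\le\frac18$ such that
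\[
\psi(\{x:x\notin S,\ x+e\in S\})\ge c_1:=a^2/(96k_0).
\]

Let $H$ be the cut graph, and let $x\notin S$ and $x+e\in S$. For each $i$, one of the edges $\{x,x+e_i\}$ and $\{x+e,x+e+e_i\}$ lies in $H$. Indeed, if $x+e+e_i\in S$, then this vertex is not in the boundary, and so $x+e_i\in S$. (This observation is standard for odd cutsets; see~\cite{Peled}.) Moreover $\psi(x+e_i)\ge\psi(x)/2$ for at least $n/2$ values of $i$. Writing $B_r=\{\psi>r\}$, we conclude that
\[
\int_0^\infty\big(|E(H[B_r])|+|E(H[B_r+e])|\big)\,dr\ge\frac{c_1n}8=\frac{c_1n}8\int_0^\infty|B_r|\,dr.
\]
So some nonempty set $B$ spans at least $c_1n|B|/16$ edges of $H$. Hence $H$ has a subgraph of minimum degree at least $c_1n/16$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $c_0$ be given by Lemma~\ref{lem:cut} for $a=(2-b)/4$. Put $q=\min\{a,2^{-4/c_0}\}$ and $s=q^2/8$. Split $N$ vertices into sets $V_1$ and $V_2$ with $|V_2|=\lfloor(\frac12-s)N\rfloor$, and choose $A\subseteq V_1$ with $|A|=\lfloor qN/4\rfloor$. Let $G$ contain all pairs inside $V_2$, and all pairs inside $V_1$ except those inside $A$. Add a random bipartite graph $G'$ between $A$ and $V_2$ with edge probability $q$.

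With probability $1-o(1)$, the vertices of $V_1\setminus A$, $A$ and $V_2$ have degrees
\[
(\tfrac12+s)N,\qquad(\tfrac12+s+\tfrac q4-qs)N\qquad\text{and}\qquad(\tfrac12-s+\tfrac{q^2}4)N
\]
respectively, up to an error of $o(N)$. So $\delta(G)\ge(\frac12+\frac s2)N$.

Up to translation, $Q_n$ has at most $(en)^m2^{nm/2}$ connected subgraphs on $m$ vertices. Those of minimum degree at least $c_0n$ have at least $c_0nm/2$ edges. The expected number of their copies in $G'$ is therefore at most
\[
\sum_{m\ge1}(en)^m2^{nm/2}N^mq^{c_0nm/2}\le\sum_{m\ge1}\big(2en2^{-n/2}\big)^m=o(1).
\]
Fix $G$ with the above minimum degree and no such copy in $G'$.

Suppose that $Q_n$ embeds into $G$, and let $S$ be the preimage of $V_1$. Then $|S|\ge2^n-|V_2|\ge a2^n$ and $|S|\le|V_1|\le(1-a)2^n$. The boundary of $S$ is mapped into $A$, so it is independent. The cut graph of $S$ is mapped into $G'$. This contradicts Lemma~\ref{lem:cut}.
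\end{proof}

\section{Applications}\label{sec:appl}

Let $C_0$ be an integer for which Theorem~\ref{thm:main} holds with $\eps/2$.

\subsection{Tiling with cubes}

\begin{proof}[Proof of Theorem~\ref{thm:tiling}]
By enlarging $C$ we may assume that $N$ is large. Choose at random disjoint sets $W_1,\dots,W_m$ of size $2^n$, where $m=\lfloor N/2^n\rfloor$. We may assume $m>C_0$. We have $N^2\exp(-\eps^22^n/2)<1$. So by Hoeffding's inequality there is a choice in which every vertex has at least $(\frac12+\frac\eps2)2^n$ neighbours in every $W_i$.

Start with $X=W_1\cup\dots\cup W_{C_0}$. For $i=C_0+1,\dots,m$, use Theorem~\ref{thm:main} to find a copy of $Q_n$ between $X$ and $W_i$. Then replace $X$ by the set of unused vertices of $X\cup W_i$, which again has size $C_02^n$. In the end fewer than $(C_0+1)2^n$ vertices are uncovered.
\end{proof}

\subsection{Dense graphs}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
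By averaging, there is a set $Y$ of $2^n$ vertices such that the density between $Y$ and its complement is at least $\frac12+\eps$. Then at least $\eps(N-2^n)$ vertices outside $Y$ have at least $(\frac12+\frac\eps2)|Y|$ neighbours in $Y$. If $N\ge(C_0/\eps+1)2^n$, then Theorem~\ref{thm:main} applies to these vertices and $Y$.
\end{proof}

\end{document}
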